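# Twisted modules of vertex operator algebras and crossed braided categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a vertex operator algebra of CFT type and $G$ a group of automorphisms of $V$. We prove that the $C_1$-cofinite twisted modules form a balanced $G$-crossed braided monoidal category in three cases: $G$ is finite and $V$ is arbitrary; $G$ is compact and $V$ is strongly finitely generated; $V$ is $C_2$-cofinite and $G$ is arbitrary. The automorphisms need not commute, have finite order, or act semisimply. Iterated tensor products represent the genus-zero conformal blocks with any number of insertions.

## Introduction

Conformal blocks of a vertex operator algebra $V$ are local systems on the configuration spaces
$$X_n=\{z\in\mathbb C^n\mid z_i\ne z_j\text{ for }i\neq j\},$$
and their behaviour under collisions of points produces braided categories. Moriwaki [Mo] described this through the parenthesized braid operad. He proved that the $C_1$-cofinite modules with finitely generated contragredients form a unital pseudo-braided category, whose multi-hom spaces are represented by tensor products if $V$ is rational and $C_2$-cofinite. Later Huang [H3], extending [HLZ], obtained a braided monoidal structure on the $C_1$-cofinite modules of any $V$.

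Here we treat the same problem in the presence of a group $G\subset\operatorname{Aut}V$. The fields may then have monodromy $g_i\in G$ around $z_i$, and the expected structure is a $G$-crossed braided category [Tu]. Huang conjectured its existence for strongly rational $V$ and finite $G$, and posed the remaining cases as an open problem (see [DH, Section 1]).

McRae [Mc] constructed it assuming a suitable tensor category of $V^G$-modules. Xu [Xu] proved Huang's conjecture, and Riesen [Ri] treated simple $C_2$-cofinite $V$ with finite $G$. Tan [Ta] proved convergence of products of twisted intertwining operators for finite abelian $G$, and Du [Du] derived relations aimed at the finite nonabelian case. For infinite abelian $G$, Huang [H4] constructed tensor product bifunctors on $C_n$-cofinite twisted modules, $n\ge2$. For conformal nets the analogous theorem is known for any discrete group [MS].

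To our knowledge, the general existence theorems for vertex operator algebras with $G\neq1$ either assume a tensor category for $V^G$, or require both that $G$ be finite and that $V$ be $C_2$-cofinite. We show that either of the last two conditions suffices.

Let $\mathcal C_g$ be the category of $C_1$-cofinite $g$-twisted modules (Definition 1.1).

**Main Theorem.** *Let $V$ be of CFT type and $G\subset\operatorname{Aut}V$. Assume one of the following, or more generally that $(V,G)$ is tame (Definition 1.2):*

- *(a) $G$ is finite;*
- *(b) $G$ is compact, acting continuously, and $V$ is strongly finitely generated;*
- *(c) $V$ is $C_2$-cofinite.*

*Then:*

1. *Conformal blocks with inputs in the categories $\mathcal C_g$ form local systems of finite rank. As functors of the output, they are represented by $C_1$-cofinite twisted modules.*
2. *Compositions of conformal blocks converge absolutely for well-separated scales, and every conformal block factors through the fusion product of a cluster of inputs.*
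3. *$\mathcal C_G=\bigoplus_{g\in G}\mathcal C_g$ is a balanced $G$-crossed braided monoidal category with unit $V$ and twist $e^{2\pi iL(0)}$. For every binary tree $A$ with $n\geq 2$ leaves,*
$$\operatorname{Hom}(\boxtimes_A(M_1,\dots,M_n),N)\cong\mathcal{CB}(M_1,\dots,M_n;N).$$

In case (c), $\mathcal C_g$ consists of all finitely generated generalized $g$-twisted modules, and $G$ may be the full automorphism group. This covers lattice algebras, affine algebras at positive integral level, and the triplet algebras with their $PSL_2(\mathbb C)$-symmetry. For $G=1$ the blocks are those of [Mo], and we recover the braided category of [H3].

### 0.1. Flat bundles and test functions

As in [FS], conformal blocks are defined by Ward identities. These are indexed by test functions, that is, sections of a flat bundle with fibre $V$. The reduction to finitely many vectors follows the idea of [Na, H1]. It needs test functions with prescribed poles. For unitary monodromy these exist by the maximum principle. For general monodromy they exist only up to poles of bounded order, and nilpotence in $V/C_2(V)$ absorbs the error.

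### 0.2. Conformal blocks and gluing

The fusion product is constructed as an inverse limit, following Kazhdan and Lusztig [KL]; see also [Mi]. Gluing follows the pattern of sewing and factorization in [TUY, GZ, Mo].

There is one additional difficulty. For infinite $G$, the Ward identities have transcendental coefficients, and the exponents at a collision can lie in infinitely many cosets of $\mathbb Z$. The theory of regular singular connections is therefore not directly available. We glue test functions by a Neumann series, a device related to the treatment of isomonodromic deformations in [GL], and apply the Frobenius method to the resulting generalized power series.

### 0.3. From conformal blocks to crossed braided categories

Factorization gives the associator, and analytic continuation along a half-turn gives the crossed braiding. No existing tensor category theorem is used. We do not claim that $\mathcal C_G$ is abelian or rigid, or that every $\mathcal C_g$ is nonzero. We also do not compare our blocks with the analytic definition of twisted intertwining operators in [DH].

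Section 1 treats twisted modules, and Section 2 test functions. Section 3 constructs fusion products and the connection. Section 4 proves convergence and factorization, and Section 5 constructs the category. Appendix A contains two lemmas on series.

## 1. Preliminaries

We first fix a definition of twisted module suited to arbitrary automorphisms, and then prove the spanning property used throughout.

### 1.1. Twisted modules

Let $V=\bigoplus_{d\ge0}V_d$ with $\dim V_d<\infty$ and $V_0=\mathbb C\mathbf 1$. Put $V_+=\bigoplus_{d>0}V_d$, and let $R_V=V/C_2(V)$ with the product $a_{-1}b$. Automorphisms fix the conformal vector $\omega$.

For $g\in G$ let
$$\mathcal F_g=\{f\in V\otimes\mathbb C[x^{\mathbb C},\log x]\mid f(e^{2\pi i}x)=gf(x)\}.$$
This is a vertex algebra with products
$$f_{(q)}f'=\sum_{j\ge0}\tfrac1{j!}(\partial_x^jf)_{q+j}f'.\tag{1.1}$$

Write the unipotent part of $g$ as $e^{2\pi i\mathsf N}$. If $a\in V_d$ is a generalized eigenvector of $g$ with eigenvalue $e^{2\pi i\lambda}$, we call $a[\lambda]=x^\lambda x^{\mathsf N}a$ a *mode* of weight $d$, exponent $\lambda$ and *degree* $d-1-\operatorname{Re}\lambda$. Bases of the generalized eigenspaces give a basis of $\mathcal F_g$ consisting of modes. We use the same notation for any finite-dimensional $G$-module.

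A *$g$-twisted module* is a vector space $M$ with a linear map $\mathcal F_g\to\operatorname{End}M$, $f\mapsto f_M$, such that $(x^jf)_Mm=0$ for $j\gg0$ and

- (T0) $(x^j\mathbf 1)_M=\delta_{j,-1}$ and $(L(-1)f)_M=-(\partial_xf)_M$;
- (T1) $[f_M,f'_M]=(f_{(0)}f')_M$;
- (T2) $(f_{(-1)}f')_M=\sum_{j\ge0}\big((x^{-j-1}f)_M(x^jf')_M+(x^{-j-1}f')_M(x^jf)_M\big)$.

These are the derivative, commutator and normal ordering formulas for $Y(f,y)=\sum_j(x^jf)_My^{-j-1}$. Together they are equivalent to the Borcherds identity. Writing $Y(f,y)=Y_M(f(y),y)$ gives the usual, possibly logarithmic, twisted modules [H2, Ba], without a chosen action of $g$.

The module is *generalized* if it is the direct sum of the generalized eigenspaces $M_\mu$ of $L(0)$. In that case (T0) and (T1) give
$$\zeta^{L(0)}f_M\zeta^{-L(0)}=(\zeta^{d-1}f(x/\zeta))_M\qquad(f\text{ of weight }d).\tag{1.2}$$
So a mode raises $\operatorname{Re}\mu$ by its degree. We call $M$ *quasi-finite* if moreover each $M_{\le r}=\bigoplus_{\operatorname{Re}\mu\le r}M_\mu$ is finite-dimensional. Put $\overline M=\prod_\mu M_\mu$ and $M^\vee=\bigoplus_\mu M_\mu^*$, and let $\pi_\mu$ be the projection onto $M_\mu$.

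**Definition 1.1.** Let $C_1(M)$ be the span of the vectors $a[\lambda]m$ with $a\in V_+$ and $\operatorname{Re}\lambda\le-1$. The category $\mathcal C_g$ consists of the quasi-finite $g$-twisted modules with $\dim M/C_1(M)<\infty$.

For $g=1$ this is the usual condition. In general it is implied by $C_2$-cofiniteness in the sense of [H4]. A graded complement of $C_1(M)$ generates $M$, so objects of $\mathcal C_g$ are finitely generated.

For $h\in G$, let ${}^hM$ be $M$ with $f$ acting as $(h^{-1}f)_M$. This is an $hgh^{-1}$-twisted module. By (1.2), $\theta_M=e^{2\pi iL(0)}$ is an isomorphism $M\to{}^gM$.

### 1.2. Tameness and cofiniteness

**Definition 1.2.** The pair $(V,G)$ is *tame* if there are graded $G$-submodules $U,U'\subset V_+$ whose images generate $R_V$ and which satisfy:

- $U$ is finite-dimensional, and its image in $R_V$ consists of nilpotent elements;
- $U'$ is a direct sum of unitarizable irreducible $G$-modules from finitely many isomorphism classes.

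In case (a) take $U=0$ and $U'=V_+$. In case (b) take $U=0$ and $U'=V_1\oplus\dots\oplus V_d$ with $d$ large. In case (c) take $U'=0$ and $U=V_1\oplus\dots\oplus V_d$ with $d$ large. From now on $(V,G)$ is tame.

The next lemma is a twisted form of the filtration arguments of [Li, Ar].

**Lemma 1.3.** *Let $M$ be a twisted module with an exhaustive increasing filtration $F_p$, indexed by a discrete set of reals bounded below, such that modes of weight $d$ send $F_p$ to $F_{p+d}$. Let $\langle\varphi\rangle$ be the operator induced on $\operatorname{gr}M$ by a mode $\varphi$. Assume that $\langle a[\lambda]\rangle=0$ for each $a$ and $\operatorname{Re}\lambda\gg0$.*

*Then these operators generate a commutative algebra $\mathsf A$. It is generated by those coming from $U$ and $U'$, and those coming from $U$ are nilpotent.*

*Proof.* Commutativity follows from (T1), since $f_{(0)}f'$ has weights less than the sum of the weights of $f$ and $f'$.

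Put $\bar a(y)=\sum_\lambda\langle a[\lambda]\rangle y^{-\lambda-1}$. The top weight component of $a[\lambda]_{(-1)}b[\lambda']$ is $(a_{-1}b)[\lambda+\lambda']$, so (T2) gives $\overline{a_{-1}b}=\bar a\,\bar b$. By (T0), $\overline{L(-1)a}=0$. Hence $a\mapsto\bar a$ is multiplicative and factors through $R_V$, which gives the generators.

For $a\in U$, the series $\bar a$ is a power of $y$ times a nilpotent Laurent series over $\mathsf A$. Its coefficients lie in every prime ideal, so they are nilpotent. ∎

For an integer $k\ge1$, call a homogeneous mode $a[\lambda]$ *$k$-deep* if either $a\in U'$ and $\lambda\le-1$, or $a\in U$ and $\operatorname{Re}\lambda\le-k$.

**Proposition 1.4.**

1. *If $M\in\mathcal C_g$, then for every $k$ the images of the $k$-deep modes span a subspace of finite codimension in $M$.*
2. *If $V$ is $C_2$-cofinite, then every finitely generated generalized $g$-twisted module lies in $\mathcal C_g$.*

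*Proof.* (1) Let $F_p$ be spanned by the vectors $\varphi^1\cdots\varphi^tm$ with $m\in M_\mu$, where $\operatorname{Re}\mu$ plus the sum of the weights of the $\varphi^j$ is at most $p$. The classes $\bar m\in\operatorname{gr}_{\operatorname{Re}\mu}M$ generate $\operatorname{gr}M$.

If $a\in V_d$ and $\operatorname{Re}\lambda>-1$, then $a[\lambda]m$ has real weight less than $d+\operatorname{Re}\mu$. So $\langle a[\lambda]\rangle$ kills the generators and hence vanishes. If $m=a[\lambda]m'$ with $a\in V_+$ and $\operatorname{Re}\lambda\le-1$, then $\bar m$ is either $0$ or $\langle a[\lambda]\rangle\overline{m'}$. By induction on the weight, a complement of $C_1(M)$ generates $\operatorname{gr}M$ over $\mathsf A$.

Modulo the ideal generated by the $k$-deep modes, $\mathsf A$ is generated by finitely many nilpotent elements. The corresponding quotient of $\operatorname{gr}M$ is thus finite-dimensional. Induction on $p$ lifts this to $M$.

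(2) Take $U'=0$. Filter $M$ by the total weight of the modes applied to a finite-dimensional graded generating subspace. Lemma 1.3 applies. So $\operatorname{gr}M$ is spanned by monomials in commuting nilpotent operators applied to that subspace, and only finitely many of the nonzero operators have degree below a given bound. Both quasi-finiteness and $C_1$-cofiniteness follow. ∎

Part (2) is close to a theorem of Tan; see [H4, Section 1].

## 2. Configuration space and test functions

This section introduces the flat bundles on which conformal blocks live, and constructs sections with prescribed singular parts.

### 2.1. Backgrounds

Let $\mathcal G_g$ be the flat $G$-bundle on $\mathbb C^\times$ whose associated sections are functions on the universal cover with $f(e^{2\pi i}x)=gf(x)$. A *background* $B$ of type $(g_1,\dots,g_n;g_0)$, $n\ge1$, consists of:

- a point $z\in X_n$ and a flat $G$-bundle on $\mathbb C\setminus\{z_1,\dots,z_n\}$;
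- *framings*, which identify this bundle with $\mathcal G_{g_i}$ near $z_i$ in the coordinate $x-z_i$, and with $\mathcal G_{g_0}$ near $\infty$ in the coordinate $x$.

A background deforms uniquely along any path in $X_n$, and the result depends only on the homotopy class of the path. We always vary backgrounds in this way.

Let $W$ be a finite-dimensional $G$-module. A *test function* with values in $W$ is a holomorphic section of the associated bundle whose expansion in modes has $\operatorname{Re}\lambda$ bounded below at each $z_i$ and bounded above at $\infty$. Test functions with values in $V$ are finite sums of those with values in the $V_d$. They are closed under (1.1) and under multiplication by rational functions with poles at the punctures.

### 2.2. Prescribed singular parts

A *cut* specifies at each puncture a half-line of values of $\operatorname{Re}\lambda$, bounded below at $z_i$ and above at $\infty$. Modes in the half-line are *regular*, and the others are *singular*. Regular modes extend the associated bundle to a holomorphic vector bundle $\mathcal E$ on $\mathbb P^1$, which varies holomorphically with $z$. We use two kinds of cuts.

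- **(I)** Here $W\subset V_d$, one finite puncture is marked, and $k\ge1$, $k'\ge\max(d,1)$ are integers. The regular modes are those of degree $\ge k'$ at $\infty$, those of degree $\le-1$ at unmarked finite punctures, and those with $\operatorname{Re}\lambda>-k$ at the marked one.
- **(II)** Here $W$ is unitarizable. The regular modes are those with $\lambda\le-1$ at $\infty$ and those with $\lambda>-1$ at finite punctures.

**Lemma 2.1.** *We have $H^1(\mathbb P^1,\mathcal E)=0$ for cuts (I) with $k$ large, and for cuts (II).*

*Proof.* The first case is Serre vanishing. In the second, $H^1$ is dual to the space of forms $\phi\,dx$ in the dual local system that pair with local sections of $\mathcal E$ to holomorphic forms.

At $z_i$ a local frame of $\mathcal E$ has exponents in $(-1,0]$, so $\phi$ is bounded there. At $\infty$ a local frame has exponents in $(-2,-1]$, so $\phi$ tends to $0$. Thus $|\phi|^2$ extends to a subharmonic function on $\mathbb C$ that vanishes at infinity, and $\phi=0$. ∎

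We always choose $k$ so that $H^1=0$. We use Grauert's theorem [GR, Chapter 10] in the following form: if $H^1$ vanishes on one fibre of a holomorphic family of bundles on $\mathbb P^1$, then it vanishes nearby, and the spaces $H^0$ form a holomorphic vector bundle there.

Put $\Omega=\{x\mid |x|\le\varepsilon^{-1},\ |x-z_i|\ge\varepsilon\text{ for all }i\}$.

**Lemma 2.2.** *Fix a cut with $H^1(\mathcal E)=0$. There are a polydisc $D$ around $z$ and constants $\varepsilon,C$ with the following property. For each singular basis mode $\varphi=a[\lambda]$ at a puncture, there is a test function $T\varphi$, holomorphic in $z\in D$, whose total singular part is exactly $\varphi$ and which satisfies*
$$|T\varphi|\le C^{1+|\operatorname{Re}\lambda|}\quad\text{on }\Omega .$$

*Proof.* Enlarge the half-line at $z_1$ to obtain a globally generated bundle $\mathcal E^\circ\supset\mathcal E$. A generic choice of sections $\gamma_1,\dots,\gamma_{\dim W}$ of $\mathcal E^\circ$ is a frame at every puncture. These sections extend to nearby $z$, and remain frames on small fixed discs around the punctures.

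Near its puncture write $\varphi=\sum_j\phi_j\gamma_j$ with $\phi_j$ meromorphic. Put $T^\circ\varphi=\sum_j\operatorname{pp}(\phi_j)\gamma_j$, where $\operatorname{pp}$ is the principal part, regarded as a rational function. Its singular part for $\mathcal E^\circ$ is that of $\varphi$. Cauchy's formula on the circle of radius $\varepsilon/2$ (or $2/\varepsilon$ at $\infty$) gives the estimate.

It remains to correct the finitely many modes that are regular for $\mathcal E^\circ$ and singular for $\mathcal E$. Since $H^1(\mathcal E)=0$, the map $H^0(\mathcal E^\circ)\to H^0(\mathcal E^\circ/\mathcal E)$ is a surjection of vector bundles near $z$. A holomorphic splitting supplies the corrections, and Cauchy's inequality bounds their coefficients. ∎

## 3. Conformal blocks and fusion products

Fix a background $B$, modules $M_i\in\mathcal C_{g_i}$, and a quasi-finite $g_0$-twisted module $N$. We define conformal blocks, represent them by a module, and construct the connection.

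### 3.1. Definition and reduction

Put $\mathcal M=\bigotimes_iM_i$, and write $|m|$ for the total real weight of a homogeneous vector. A test function $f$ acts on $\mathcal M$ by $f\cdot m=\sum_if_im$, where $f_i$ is its expansion at $z_i$ acting on $M_i$. Its expansion $f_\infty$ acts on $\overline N$.

**Definition 3.1.** A *conformal block* is a linear map $\Phi:\mathcal M\to\overline N$ satisfying the Ward identities $\Phi(f\cdot m)=f_\infty\Phi(m)$ for all test functions $f$. They form a space $\mathcal{CB}_B(M_1,\dots,M_n;N)$.

Equivalently, $\Phi$ is a functional on $\mathcal H=N^\vee\otimes\mathcal M$ that kills all vectors
$$f\cdot(\nu\otimes m)=\nu\otimes f\cdot m-f_\infty^t\nu\otimes m .$$
Put $\mathcal H_r=(N_{\le r})^*\otimes\mathcal M$.

Let $\varphi$ be a $k$-deep mode at $z_i$. Consider a collection $F$ of expansions at the punctures, with coefficients in a commutative algebra $R$. We call $F$ *reducing* for $(i,\varphi)$ if:

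- at the finite punctures it consists of $\varphi$ and of modes of smaller degree;
- at $\infty$ it has only modes of degree $\ge0$.

For $R=\mathbb C$, the function $T\varphi$ is reducing. Here we use the cut (I) for $U\cap V_d$ and the cut (II) for the irreducible summands of $U'$. Only finitely many $G$-modules occur, so one $k$ and one $D$ serve for all of them. At $\infty$ these functions have $\operatorname{Re}\lambda\le-1$.

**Lemma 3.2.** *Suppose a reducing $F$ is given for each $i$ and each member of a basis of the $k$-deep modes at $z_i$. Then there is $b$ such that:*

- *$\mathcal M_{\le b}$ generates $R\otimes\mathcal M$ modulo the elements $F\cdot m$;*
- *the finite-dimensional space $(N_{\le r})^*\otimes\mathcal M_{\le b}$ generates $R\otimes\mathcal H_r$ modulo the elements $F\cdot w$, $w\in\mathcal H_r$.*

*Proof.* By Proposition 1.4, a homogeneous $m$ with $|m|$ large is a sum of vectors $\varphi_im'$, with $\varphi$ $k$-deep and $|m'|+\deg\varphi=|m|$. Subtracting $F\cdot m'$, or $F\cdot(\nu\otimes m')$, leaves terms of smaller weight in $\mathcal M$ and does not increase the weight of $\nu$. Induction on $|m|$ terminates by quasi-finiteness. ∎

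### 3.2. Representativity

**Theorem 3.3.** *There are $P\in\mathcal C_{g_0}$ and a block $\iota:\mathcal M\to\overline P$ such that, for every quasi-finite $N$, composition with $\iota$ is a bijection*
$$\operatorname{Hom}(P,N)\cong\mathcal{CB}_B(M_1,\dots,M_n;N).$$
*In particular, these spaces are finite-dimensional.*

*Proof. Step 1: a filtration.* For $K\in\mathbb Z$, let $\mathfrak L^K$ be the space of test functions whose modes at $\infty$ all have degree $\ge K$. Then $\mathfrak L^J{}_{(0)}\mathfrak L^K\subset\mathfrak L^{J+K}$.

Put $\mathcal M^K=\mathcal M$ for $K\le0$. For $K\ge1$, let $\mathcal M^K$ be spanned by the vectors $f^1\cdots f^tm$ with $f^j\in\mathfrak L^{K_j}$, $K_j\ge1$ and $\sum_jK_j\ge K$. Commuting an operator through such a product, by induction on $t$, gives
$$\mathfrak L^J\mathcal M^K\subset\mathcal M^{J+K}\qquad(J,K\in\mathbb Z).\tag{3.1}$$

Let $\mathfrak L_-\subset\mathfrak L^1$ consist of the $V_+$-valued test functions with $\operatorname{Re}\lambda\le-1$ at $\infty$. Lemma 3.2 gives $\mathcal M=\mathcal M_{\le b}+\mathfrak L_-\mathcal M$, and hence
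$$\mathcal M=\sum_{t<K}\mathfrak L_-^t\mathcal M_{\le b}+\mathcal M^K .$$
The subspace $\mathfrak L_-\cap\mathfrak L^K$ has finite codimension in $\mathfrak L_-$. Therefore $\mathcal M/\mathcal M^K$ is finite-dimensional.

*Step 2: the grading.* Put $\widehat{\mathcal M}=\varprojlim\mathcal M/\mathcal M^K$. By Lemma 2.2 with large $k'$, any expansion at $\infty$ is approximated by test functions to arbitrarily high degree. By (3.1) it acts continuously on $\widehat{\mathcal M}$, and (T0) and (T1) pass to the limit.

The operator $L(0)=x\omega$ preserves the filtration. Let $\mu_0$ be the least real part of its eigenvalues on $\mathcal M/\mathcal M^1$. The space $\mathcal M^K/\mathcal M^{K+1}$ is obtained from $\mathcal M/\mathcal M^1$ by applying products of modes of total degree $\ge K$. So its eigenvalues have real part $\ge\mu_0+K$.

The inverse system therefore stabilizes in each bounded range of weights. It follows that $\widehat{\mathcal M}=\overline P$, with the product topology, for a quasi-finite graded space $P$ that is stable under the modes. Let $\iota$ be the canonical map. Its image is dense.

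*Step 3: normal ordering.* Let $f,f'$ be test functions and $m\in\mathcal M$. Write $Y_i(f)=Y(f_i,x-z_i)$, and let $Y_i(f)_-$ be its principal part. The rational function $\sum_iY_i(f')_-m$ takes values in a finite-dimensional subspace of $\mathcal M$. Its expansion at $\infty$ is $\sum_{j\ge0}x^{-j-1}(x^jf')\cdot m$. Therefore the right side of (T2), applied to $m$, converges in $\widehat{\mathcal M}$ to
$$\sum_{i,l}\operatorname{Res}_{x=z_l}\big(Y_l(f)Y_i(f')_-+Y_l(f')Y_i(f)_-\big)m.$$

The terms with $i=l$ add up to $(f_{(-1)}f')\cdot m$, by (T2) for each $M_i$. The remaining terms pair off into the sums of all residues of the rational functions $Y_l(f)_-Y_i(f')_-m$ with $i\neq l$. These are $O(x^{-2})$ at $\infty$, so the sums vanish.

For $f\in\mathfrak L^J$ and $f'\in\mathfrak L^{J'}$, each term of (T2) maps $\mathcal M^K$ into the closure of $\mathcal M^{K+J+J'+1}$. So (T2) extends by continuity to modes acting on $P$. Thus $P$ is a twisted module and $\iota$ is a block.

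*Step 4: cofiniteness and universality.* The space $\iota(\mathfrak L_-\mathcal M)$ lies in the closure of $C_1(P)$. Hence $\mathcal M_{\le b}$ surjects onto every $(P/C_1(P))_{\le r}$, and $P\in\mathcal C_{g_0}$.

A block with output $N$ sends $\mathcal M^K$ into weights tending to infinity with $K$. It therefore extends uniquely to a continuous map $\overline P\to\overline N$ commuting with all modes, and this restricts to a homomorphism $P\to N$. Conversely, any homomorphism composed with $\iota$ is a block. Finite-dimensionality follows because $P$ is finitely generated. ∎

We call $P$ the *fusion product* on $B$.

### 3.3. The connection

A holomorphic family of functionals $\Phi_z$ on $\mathcal H$ is *horizontal* if $\partial_{z_i}\Phi_z(w)=\Phi_z(L(-1)_iw)$ for all $i$ and $w$.

**Lemma 3.4.** *Let backgrounds and functionals depend holomorphically on a point of a connected complex manifold. If the Ward identities of weight $d$ hold on a nonempty open set, then they hold everywhere.*

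*Proof.* Locally, for all large bounds on the pole orders, the test functions of weight $d$ form a holomorphic vector bundle, by Grauert's theorem. For fixed $w$, the map $F\mapsto\Phi(F\cdot w)$ is a holomorphic section of its dual. Apply the identity theorem. ∎

**Theorem 3.5.** *Locally in $z$, each block extends uniquely to a horizontal family of blocks. The spaces $\mathcal{CB}_B$ form a local system on the space of backgrounds.*

*Proof.* Take a polydisc $D$ on which the reducing functions $T\varphi$ are defined, and a block $\phi$ at any point $z^1\in D$. A horizontal extension must have the Taylor series
$$\Phi(w)=\phi\Big(\exp\Big(\sum_i(z_i-z_i^1)L(-1)_i\Big)w\Big).$$
This proves uniqueness. For existence, take this formula as the definition of a formal series.

Put $\nabla_i=\partial_{z_i}+L(-1)_i$. Then $\partial_{z_i}\Phi(\xi)=\Phi(\nabla_i\xi)$ for germs $\xi$ of $\mathcal H$-valued functions. For a germ $F$ of a family of test functions, (T0) and (T1) give $[\nabla_i,F\cdot{}]=(\partial_{z_i}F)\cdot{}$, where the derivative is taken at fixed $x$ in a flat frame. Hence all Taylor coefficients of $\Phi(F\cdot w)$ vanish.

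Apply Lemma 3.2 with $R=\mathcal O(D)$. The values of $\Phi$ on $\mathcal H_r$ are $\mathcal O(D)$-combinations of the entries of a finite vector $u$, and $\partial_{z_i}u=A_iu$ with $A_i$ holomorphic on $D$. Solving the induced linear equation along segments from $z^1$ gives a holomorphic function on $D$ with Taylor series $u$. Thus $\Phi$ is holomorphic on $D$, and it is a family of blocks by Lemma 3.4. Since $z^1\in D$ was arbitrary, we obtain a local system. ∎

## 4. Composition of conformal blocks

We now glue backgrounds along a tree. Section 4.1 defines the formal composition of blocks, and Section 4.2 glues test functions. Sections 4.3 and 4.4 prove convergence and factorization.

### 4.1. Trees and formal series

Consider a rooted tree with a set $E$ of edges, and a background $B_v$ with coordinate $x_v$ at each vertex. An edge $e$ joins the puncture $\infty$ of its lower vertex $e^-$ to a finite puncture $z_e$ of its upper vertex $e^+$, and the two punctures carry the same element of $G$. The other finite punctures are *leaves*. **Throughout Section 4, each vertex has at least one leaf.**

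The positions $z$ of all finite punctures vary in a small polydisc $D$. Put
$$\Sigma=\{s\in\mathbb C\mid\operatorname{Re}s\ge S,\ |\operatorname{Im}s|\le1\},\qquad\zeta_e=\exp(-s_e).$$
For $S$ large and $s\in\Sigma^E$, the identifications $x_{e^+}-z_e=\zeta_ex_{e^-}$ define a background $B_s$. Its coordinate is the root coordinate $x=y_v+\rho_vx_v$, where $\rho_v$ is the product of the $\zeta_e$ above $v$. Its framings are obtained by scaling.

Place objects of $\mathcal C_G$ at the leaves and a quasi-finite module $N$ at the root. Define $\mathcal H$ and $\mathcal H_r$ as before. A functional $\Phi$ on $B_s$ has the *normalized form*
$$u(w)=\Phi\Big(\prod_l\rho_{v(l)}^{L(0)_l}\,w\Big),\tag{4.1}$$
where $v(l)$ is the vertex of the leaf $l$.

By a *series* we mean a formal sum $u=\sum_{\alpha\in\mathbb C^E}u_\alpha$ with $u_\alpha=\zeta^\alpha p_\alpha$, where $p_\alpha$ is polynomial in $s$ and holomorphic in $z$. We require that each $\operatorname{Re}\alpha_e$ be bounded below, and that only finitely many terms have $\sum_e\operatorname{Re}\alpha_e$ below a given bound. The least such sum is the *valuation* $\operatorname{val}u$.

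Fix an edge $e_0$ whose lower vertex $v_0$ has only leaves. Write $s_0,\zeta_0,\alpha_0$ for the corresponding variables, and put
$$\|u\|=\sum_\alpha\sup\,|u_\alpha|\exp\big(\tfrac12\operatorname{Re}\alpha_0\,(\operatorname{Re}s_0-S)\big).\tag{4.2}$$
The supremum is over $s_0\in\Sigma$, with the other variables in a compact set. Finiteness of $\|u\|$ will mean finiteness for every such set. This norm is submultiplicative.

We call $u$ *convergent* if $\|\zeta_0^Ku\|<\infty$ for some $K\ge0$. It then converges normally on $D\times\Sigma^E$. Let $\mathcal A$ be the ring of series of finite norm in which each term either has $\operatorname{Re}\alpha_0>0$ or does not involve $s_0$.

Now place objects of $\mathcal C_G$ on the edges too, and a horizontal family of blocks $\Psi_v$ at each vertex. Their *formal composition* $u(w)$ is obtained by composing the $\Psi_v$, inserting $\zeta_e^{L(0)}\pi_{\mu_e}$ on each edge, and summing over the $\mu_e$. This is a series.

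A *formal test function of weight $\kappa\in\mathbb R$* is a family of series $F_v$, whose coefficients are test functions on $B_v$, such that
$$F_{e^+}(z_e+\zeta_ex)=\zeta_e^{\kappa-1}F_{e^-}(x)\tag{4.3}$$
holds mode by mode on every edge. For an actual test function $F$ on $B_s$, the functions $F_v=\rho_v^{1-\kappa}F$ satisfy (4.3).

If the values lie in $V_d$ and $\kappa=d$, the expansions of the $F_v$ at the leaves and at $\infty$ of the root define $F\cdot w$. By (1.2), the Ward identities on $B_s$ take the form $u(F\cdot w)=0$ in the normalization (4.1).

**Lemma 4.1.** *A formal composition satisfies $u(F\cdot w)=0$ for each $V_d$-valued formal test function of weight $d$. If at the root $\Psi_v$ is only a linear functional, then $u(F\cdot w)$ equals the composition in which $F_v$ acts on all arguments of that functional.*

*Proof.* Add the Ward identities of the vertices. Each edge contributes an insertion of $F_{e^+}$ above $\zeta_e^{L(0)}$ and, with the opposite sign, an insertion of $F_{e^-}$ below it. A given exponent $\alpha$ involves finitely many coefficients of $F$ and finitely many intermediate weights. Since the weights of the modules are bounded below, it involves finitely many modes. We may therefore compare mode by mode, and the two insertions cancel by (1.2) and (4.3). Omitting the identity at the root gives the second statement. ∎

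### 4.2. Gluing of test functions

Fix $W$ and choose cuts of the same kind at all vertices.

- For cuts (I), mark a leaf at each vertex and put $\kappa=d$.
- For cuts (II), choose $\kappa\in(0,1)$ so small that no mode on an edge has its exponent in $(-1,-1+\kappa]$.

For a mode $\varphi=a[\lambda]$ on an edge $e$, put $|\varphi|=|\kappa-1-\operatorname{Re}\lambda|$. Call $\varphi$ *ascending* if $\operatorname{Re}\lambda\le\kappa-1$, and *descending* otherwise. Ascending modes are *incoming* at $e^+$ and *outgoing* at $e^-$. For descending modes it is the reverse.

There is $\eta>0$ such that all regular modes on edges are outgoing and have $|\varphi|\ge\eta$. For cuts (I) we can take $\eta=1$. In particular, $T\varphi$ is defined at the vertex where $\varphi$ is incoming.

Let $\Xi_{\psi\varphi}$ be the coefficient of the outgoing basis mode $\psi$ in $T\varphi$. By Lemma 2.2 and Cauchy's inequality, after increasing $C$,
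$$|\Xi_{\psi\varphi}|\le C^{1+|\varphi|+|\psi|},\qquad\Xi_{\psi\varphi}=0\ \text{ unless }|\psi|\ge\eta .$$

Condition (4.3) says that the incoming coefficients are obtained from the outgoing ones by a block diagonal matrix $\Theta$. The block containing $\varphi$ has size at most $\dim W$. Its entries are $\zeta_e^\beta$ times polynomials in $s_e$ of bounded degree and with bounded coefficients, where $\operatorname{Re}\beta=|\varphi|$ and $\operatorname{Im}\beta$ is bounded. For large $S$ and $|\varphi|\ge\eta$, their norms are at most $\exp(-|\varphi|S/2)$.

A *source* is a family $f=(f_v)$ of test functions with no incoming modes on the edges. Let $f^{\rm out}$ be its vector of outgoing coefficients, and put
$$c=\sum_{j\ge0}(\Theta\Xi)^j\Theta f^{\rm out},\qquad F_v=f_v+\sum_{\varphi\text{ incoming at }v}c_\varphi T\varphi.\tag{4.4}$$

**Lemma 4.2.** *For small $D$ and large $S$, independent of $f$, the following hold.*

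1. *$F$ is a formal test function of weight $\kappa$. At the leaves and at $\infty$ of the root, $F-f$ has only regular modes, and their coefficients are convergent. These coefficients lie in $\mathcal A$ if all modes of $f$ on the edges are regular.*
2. *For fixed $(z,s)\in D\times\Sigma^E$, the sum of $F$ is a test function on $B_s$, and every test function on $B_s$ arises in this way.*

*Proof.* Each application of $\Theta\Xi$ raises the valuation by at least $\eta$, and $\operatorname{val}c_\varphi\ge|\varphi|$. So (4.4) is formally defined. It solves
$$c=\Theta(f^{\rm out}+\Xi c),\tag{4.5}$$
which is (4.3).

In the norm $\sum_\varphi C^{|\varphi|}\|c_\varphi\|$, the operator $\Theta\Xi$ has norm at most
$$C\dim W\sum_{|\psi|\ge\eta}\big(C^2\exp(-S/2)\big)^{|\psi|}.$$
This is less than $1/2$ for large $S$. Cauchy's inequality gives $f^{\rm out}_\psi=O(C^{|\psi|})$. Hence $\zeta_0\Theta f^{\rm out}$ has finite norm, and so does $\Theta f^{\rm out}$ itself if only regular modes occur. In the latter case, a product of entries of $\Theta$ and $\Xi$ in (4.4) either has $\operatorname{Re}\alpha_0\ge\eta$ or does not involve $s_0$. Together with Lemma 2.2 this proves (1).

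For fixed $(z,s)$, the sum defining $F_v$ converges uniformly on the region $\Omega$ of $B_v$. By the maximum principle in a frame of $\mathcal E$, it also converges near the leaves and near $\infty$ of the root. On each edge, the Laurent series from the two sides agree by (4.5). This common series converges on two concentric annuli, hence between them. So the $F_v$ glue to a test function.

Conversely, let $F$ be a test function on $B_s$, and let $c$ be its vector of incoming coefficients. Apply Cauchy's inequality on the outgoing side of each edge, and then $\Theta$. This gives $\sum_\varphi C^{|\varphi|}|c_\varphi|<\infty$. The differences $f_v=F_v-\sum_\varphi c_\varphi T\varphi$ have no incoming modes, so they extend to test functions on $B_v$. Now $c$ solves (4.5) for this source, and the solution is unique because $\Theta\Xi$ is a contraction. ∎

### 4.3. Convergence

**Lemma 4.3.** *There are $k,D,S$, independent of the modules, with the following property. For each leaf $l$ and each $k$-deep basis mode $\varphi$ of weight $d$, there is a formal test function of weight $d$ that is reducing for $(l,\varphi)$ over $\mathcal A$. Its sums are test functions on $B_s$.*

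*Proof.* Let $v=v(l)$. Apply Lemma 4.2 to the source that equals $T\varphi$ at $v$ and $0$ elsewhere. Only finitely many $G$-modules occur, so $k,D,S$ can be chosen uniformly. If $\varphi$ comes from $U$, the result has the required properties.

If $\varphi$ comes from $U'$, the result $F^\circ$ has weight $\kappa\in(0,1)$, and we must change its weight to $d$. Let $y_l$ be the position of $l$ in the coordinate $x$. Put
$$F_{v'}=\Big(\frac{\rho_v}{\rho_{v'}}\Big)^{d-\kappa}Q\,F^\circ_{v'},\qquad Q=\begin{cases}1&(v=v_0),\\ \big((x-y_{v_0})/(y_l-y_{v_0})\big)^d&(v\ne v_0).\end{cases}$$
Then $F$ satisfies (4.3) with weight $d$.

For $v\ne v_0$, the difference $y_l-y_{v_0}$ is a monomial times a polynomial with nonzero constant term, both in the variables $\zeta_e$ with $e\ne e_0$. Its inverse lies in $\mathcal A$ for large $S$. The multiplier of $F^\circ_{v'}$ depends on $\zeta_0$ only in two cases:

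- through $\zeta_0^{d-\kappa}$, when $v=v_0\ne v'$;
- through $\zeta_0^\kappa$, when $v'=v_0\ne v$, because $x-y_{v_0}=\rho_{v_0}x_{v_0}$.

Both exponents are positive, so all coefficients lie in $\mathcal A$.

The multiplier is a polynomial in $x_{v'}$ and equals $1$ at $l$. Hence every mode at the leaves other than $\varphi$ has larger exponent than $\varphi$. At $\infty$ the exponents are at most $d-1$, so the degrees are nonnegative. ∎

Put $\Lambda=\sum_{l\text{ at }v_0}(L(0)+z_lL(-1))_l$. The equation
$$-\partial_{s_0}u(w)=u(\Lambda w)\tag{4.6}$$
holds for a formal composition, by the Ward identity for $x_{v_0}\omega$. It also holds for the normalized form of a horizontal family on $B_s$, by the chain rule.

In both cases $u$ kills the relations of Lemma 4.3. By Lemma 3.2, its values on $\mathcal H_r$ are $\mathcal A$-combinations of the entries of a finite vector $\mathbf u$, and
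$$\partial_{s_0}\mathbf u=A\mathbf u,\qquad A\in\operatorname{Mat}(\mathcal A).\tag{4.7}$$

**Theorem 4.4.** *There are $D$ and $S$, independent of the modules, the blocks and $w$, such that every formal composition $u(w)$ converges normally on $D\times\Sigma^E$. Its sum is the normalized form of a horizontal family of blocks on $B_s$.*

*Proof.* Choose $D$ and $S$ so that Lemma 4.3 applies to all subtrees containing the root, and use induction on $|E|$. For $E=\emptyset$ there is nothing to prove.

The part of $u(w)$ with $\operatorname{Re}\alpha_0\le t$ is a finite sum of terms $\zeta_0^\mu s_0^j$, each multiplied by a holomorphic function of $z$ and by a composition for the tree with $v_0$ removed. These compositions converge normally by induction. So (4.7) and Lemma A.1 show that $u(w)$ is convergent.

Fix $d$, and apply Lemma 4.2 to $W=V_d$ with cuts (I). On a nonempty open set of $(z,s)$, which may depend on $d$, every test function of weight $d$ is the sum of a formal one with convergent coefficients. By Lemma 4.1, the Ward identities of weight $d$ hold on this set. By Lemma 3.4, they hold everywhere.

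Finally, differentiate termwise. The derivative in the position of a puncture inserts $L(-1)$ there, and the derivative in $s_e$ inserts $-L(0)$ on $e$. The Ward identities for $\omega$ and $x_v\omega$ move these insertions down to the leaves. Through (4.1), the result is
$$d\Phi(w)=\sum_l\Phi(L(-1)_lw)\,dy_l.$$
This equation determines the Taylor series of $\Phi$ from one value. So $\Phi$ is the pullback of a horizontal family given by Theorem 3.5. ∎

For a tree with one edge, attached at the $p$-th puncture, we denote the composition by $\Psi\circ_p\Psi'$. It is natural in all modules.

Write $\gamma_*$ for analytic continuation along a path $\gamma$. Let $\gamma$ and $\gamma'$ be paths of upper and lower backgrounds. By compactness, one large $s$ works along both paths, and gluing gives a path $\gamma\circ_p\gamma'$. Theorem 4.4 yields
$$(\gamma\circ_p\gamma')_*(\Psi\circ_p\Psi')=\gamma_*\Psi\circ_p\gamma'_*\Psi'.\tag{4.8}$$

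### 4.4. Factorization

Take a tree with one edge, with upper background $B$ and lower background $B'$. Let $\mathcal M'$ be the tensor product of the inputs of $B'$, and let $\iota':\mathcal M'\to\overline{P'}$ be their fusion product.

**Theorem 4.5.** *The map $\Psi\mapsto\Psi\circ_p\iota'$ is a bijection*
$$\mathcal{CB}_B(\dots,P',\dots;N)\longrightarrow\mathcal{CB}_{B_s}(\dots;N).$$

*Proof.* Fix $z$. If $\Psi\circ_p\iota'=0$, then its series vanishes by Lemma A.2(1). Each $\pi_\mu\iota'$ is surjective, so $\Psi=0$.

For surjectivity, extend a block on $B_s$ horizontally in $s$, and let $u$ be its normalized form. By (4.7) and Lemma A.2, each value of $u$ is the sum of a unique convergent series. On $\mathcal H_r$ the valuations are bounded below by a constant $-b_r$. By uniqueness of expansions, these series satisfy (4.6). They also satisfy $u(F\cdot{})=0$ for every $F$ in (4.4) with cuts (I) and $W=V_d$, for every $d$.

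Write vectors of $\mathcal H$ as $w\otimes m'$ with $m'\in\mathcal M'$.

*Step 1: continuity.* We claim that, for $w\otimes m'\in\mathcal H_r$ and $m'\in\mathcal M'^K$,
$$\operatorname{val}u(w\otimes m')\ge K/2-b_r.\tag{4.9}$$
This is clear for $K\le0$. For $K\ge1$ we use induction. We may assume $m'=f'm''$, where $f'\in\mathfrak L^J$ has a single weight, $J\ge1$ and $m''\in\mathcal M'^{K-J}$.

Use $f'$ as a source at the lower vertex. Then
$$u(w\otimes f'm'')=-\sum_{\varphi\text{ ascending}}c_\varphi\,u\big((T\varphi\cdot w)\otimes m''\big)-\sum_{\varphi\text{ descending}}c_\varphi\,u\big(w\otimes T\varphi\cdot m''\big).$$
All arguments remain in $\mathcal H_r$. In the first sum, $\operatorname{val}c_\varphi\ge J$. In the second, only modes with $|\varphi|\ge1$ occur, $\operatorname{val}c_\varphi\ge J+|\varphi|$, and $T\varphi\in\mathfrak L^{-\lceil|\varphi|\rceil}$. Since $\lceil|\varphi|\rceil\le2|\varphi|$, the claim follows from (3.1) and the induction hypothesis.

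*Step 2: the functional.* By (4.9), $u(w\otimes\cdot)$ extends continuously to $\overline{P'}$, with values in formal series. Equation (4.6) becomes $-\partial_su(w\otimes\xi)=u(w\otimes L(0)\xi)$.

For $\xi\in P'_\mu$, the series $u(w\otimes\xi)$ is therefore $\zeta^\mu$ times a polynomial in $s$. Let $\Psi(w\otimes\xi)$ be its value at $s=0$. Then $u(w\otimes\xi)=\Psi(w\otimes\zeta^{L(0)}\xi)$. So $u$ is the formal composition of the functional $\Psi$ with $\iota'$.

*Step 3: Ward identities.* Let $f$ be a test function of weight $d$ on $B$. Write $f=f^0+\sum_\varphi t_\varphi T\varphi$, where the sum is finite and runs over ascending modes, and $f^0$ has no incoming modes. Let $J$ bound the degrees of these $\varphi$.

By Lemma 2.2, for each ascending basis mode $\varphi$ of degree $\le J$ there is a test function $f'_\varphi$ on $B'$ that equals $\varphi$ at $\infty$ up to modes of degree $\ge J+1$. Apply (4.4), extended linearly, to the source
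$$\Big(f^0,\ \sum_\varphi(\Theta^{-1}t)_\varphi f'_\varphi\Big).$$
On ascending modes, $\Theta f^{\rm out}$ equals $t$ up to valuation $\ge1$. On descending modes it has valuation $\ge0$. Hence the upper component of $F$ is $f$ up to valuation $\ge1$.

Given $\xi\in P'_\mu$, use density to choose $m'$ with $\iota'm'=\xi$ up to real weights $\ge\operatorname{Re}\mu+1$. By Lemma 4.1, the term of exponent $\mu$ in $u(F\cdot(w\otimes m'))=0$ is
$$\Psi\big(f\cdot(w\otimes\zeta^{L(0)}\xi)\big)=0.$$
Setting $s=0$ shows that $\Psi$ is a block. ∎

## 5. Crossed braided category structure

We specialize to real configurations, prove that composition is unital and associative, and then construct the category.

### 5.1. Standard backgrounds and vacuum insertion

For real $z_1>\dots>z_n$, the *standard background* is trivialized on the closed lower half-plane minus the punctures. Its framings agree with this trivialization for arguments in $[-\pi,0]$. A large counterclockwise loop encircles $z_1,\dots,z_n$ in this order, so the type is $(g_1,\dots,g_n;g_1\cdots g_n)$.

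Let $\mathcal{CB}(M_1,\dots,M_n;N)$ be the space of horizontal families of blocks over this convex set of configurations. Gluing standard backgrounds with real $s$ gives standard backgrounds. Evaluation at $z=0$ gives $\mathcal{CB}(M;N)=\operatorname{Hom}(M,N)$.

Place $M$ at $0$ and $V$ at a real point $y\ne0$. The test functions are spanned by $(x-y)^qf$ with $f\in\mathcal F_g$ and $q\in\mathbb Z$. The Borcherds identity says precisely that $Y_M(a,y)m$ is a block. Taking $\arg y=0$ and $\arg y=-\pi$ gives
$$Y^{\mathsf l}\in\mathcal{CB}(V,M;M),\qquad Y^{\mathsf r}\in\mathcal{CB}(M,V;M).$$

**Lemma 5.1.** *If there is at least one other input, evaluation at $\mathbf 1$ is a bijection*
$$\mathcal{CB}(\dots,V,\dots;N)\to\mathcal{CB}(\dots,\dots;N).$$

*Proof.* Let $y$ be the position of $V$. Test functions without a pole at $y$ kill $\mathbf 1$, and $L(-1)\mathbf 1=0$. So the map is well defined.

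By Lemma 2.2, there is a test function whose action at $y$ sends $\mathbf 1$ to any given $a\in V$. Its Ward identity proves injectivity.

A block $\Phi$ is the image of its composition with $Y^{\mathsf l}$ or $Y^{\mathsf r}$ at a neighbouring input, because $Y_M(\mathbf 1,y)=\mathrm{id}$. If $\Phi$ has only one input, this is ordinary composition with a homomorphism. ∎

### 5.2. Associativity

**Proposition 5.2.** *For blocks with at least two inputs on standard backgrounds, the compositions $\circ_p$ satisfy both associativity axioms of an operad.*

*Proof.* Each axiom compares the two orders of gluing in a tree with two edges. Suppose first that every vertex has a leaf. By Theorem 4.4, the double series converges absolutely to a horizontal family.

Fix a large parameter on either edge, and sum over that edge first. The result is the series of the corresponding iterated composition, and it converges to that composition when the other parameter is large. Both iterated compositions therefore agree with the double sum at some configuration, and hence everywhere.

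The only remaining tree has a root with exactly two inputs, both of them edges. By Lemma 5.1, its root block is obtained by inserting $\mathbf 1$ into a block with an additional leaf. Apply the first case and evaluate at $\mathbf 1$. ∎

### 5.3. Proof of the Main Theorem

A *$G$-crossed braided monoidal category* is a $G$-graded monoidal category with a monoidal $G$-action that conjugates the grading, together with natural isomorphisms
$$\beta_{M,M'}:M\boxtimes M'\to{}^gM'\boxtimes M\qquad(M\in\mathcal C_g).$$
These commute with the action and satisfy the following identities, with associators suppressed, for $M'\in\mathcal C_h$:
$$\beta_{M,M'\boxtimes M''}=(1\boxtimes\beta_{M,M''})(\beta_{M,M'}\boxtimes1),\qquad\beta_{M\boxtimes M',M''}=(\beta_{M,{}^hM''}\boxtimes1)(1\boxtimes\beta_{M',M''}).\tag{5.1}$$
A *balance* is a natural isomorphism $\theta_M:M\to{}^gM$ that commutes with the action and satisfies $\theta_{M\boxtimes M'}=\beta\beta(\theta_M\boxtimes\theta_{M'})$.

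**Theorem 5.3.** *If $(V,G)$ is tame, then $\mathcal C_G$ is a balanced $G$-crossed braided monoidal category with unit $V$ and $\theta=e^{2\pi iL(0)}$. Every iterated product $\boxtimes_A(M_1,\dots,M_n)$ represents $\mathcal{CB}(M_1,\dots,M_n;-)$.*

*Proof. Products.* Let $M\boxtimes M'$ be the fusion product on the standard background at $(1,0)$. Extend its block $\iota$ horizontally. By Theorems 3.3 and 3.5, $\iota$ is universal, and $\boxtimes$ is a bifunctor $\mathcal C_g\times\mathcal C_h\to\mathcal C_{gh}$.

For a binary tree $A$, composing copies of $\iota$ gives a block $\iota_A$ with output $\boxtimes_A(M_1,\dots,M_n)$. It is well defined by Proposition 5.2. It is universal by Theorem 4.5 and induction on $n$.

*Associator.* Define it as the unique isomorphism carrying $\iota_{(12)3}$ to $\iota_{1(23)}$. By naturality of composition and Proposition 5.2, each arrow of the pentagon carries the block $\iota_A$ of its source to that of its target. The pentagon commutes by universality.

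*Unit.* Lemma 5.1 shows that $Y^{\mathsf l}$ and $Y^{\mathsf r}$ are universal. They give isomorphisms $V\boxtimes M\cong M\cong M\boxtimes V$. The two sides of the triangle axiom correspond to the blocks $\iota\circ_1Y^{\mathsf r}$ and $\iota\circ_2Y^{\mathsf l}$. Both evaluate to $\iota$ at $\mathbf 1$, so they are equal.

*Action.* The map $f\mapsto hf$ identifies the test functions for $(g_i)$ with those for $(hg_ih^{-1})$. Thus the blocks of $({}^hM_1,\dots,{}^hM_n;{}^hN)$ are the same linear maps as those of $(M_1,\dots,M_n;N)$. The construction in Theorem 3.3 gives ${}^h(M\boxtimes M')={}^hM\boxtimes{}^hM'$, with the same $\iota$. Composition and analytic continuation are unchanged, since $h$ fixes $\omega$. Together with the isomorphisms $h:{}^hV\to V$, which fix $\mathbf 1$, this is a monoidal action.

*Braiding.* Let $\sigma$ be the clockwise half-turn $z_1-z_2=e^{-\pi it}$, $0\le t\le1$. The point carrying $M\in\mathcal C_g$ passes below the point carrying $M'$, and keeps its standard framing. The framing of $M'$ is now reached from the lower half-plane after one clockwise loop around $M$. So a test function $f$ acts on $M'$ through $g^{-1}f$. Hence
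$$\sigma_*:\mathcal{CB}(M,M';N)\xrightarrow{\ \sim\ }\mathcal{CB}({}^gM',M;N).$$
Define $\beta$ by $\beta\circ\iota=\sigma_*^{-1}\iota$. It is a natural isomorphism and commutes with the action.

Say that a morphism between iterated products *realizes* a path $\gamma$ if it sends $\iota_A$ to $\gamma_*^{-1}\iota_{A'}$. Such a morphism is determined by the homotopy class of $\gamma$, and composites realize concatenations.

Associators realize constant paths. By (4.8), the morphisms
$$\beta\boxtimes1,\quad1\boxtimes\beta,\quad\beta_{M,M'\boxtimes M''},\quad\beta_{M\boxtimes M',M''}$$
realize $\mathrm{id}\circ_1\sigma$, $\mathrm{id}\circ_2\sigma$, $\sigma\circ_2\mathrm{id}$ and $\sigma\circ_1\mathrm{id}$, respectively. Moving one point past a pair is homotopic to moving it past the two points in turn. This proves both identities in (5.1).

*Balance.* By horizontality and the Ward identity for $x\omega$,
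$$\Phi_{\zeta z}=\zeta^{L(0)}\Phi_z\big(\zeta^{-L(0)}\otimes\zeta^{-L(0)}\big).$$
The path $\sigma^2$ is homotopic to the rotation $\zeta=e^{-2\pi it}$. Therefore $(\sigma^2)_*^{-1}\iota=\theta\,\iota\,(\theta^{-1}\otimes\theta^{-1})$. By universality, $\beta\beta(\theta\boxtimes\theta)=\theta$. Finally, $\theta$ is natural and commutes with the action. ∎

Together with Theorems 3.3, 3.5, 4.4 and 4.5, this proves the Main Theorem. The description of $\mathcal C_g$ in case (c) is Proposition 1.4(2).

## Appendix A. Expansion and convergence

We keep the notation of Section 4.1.

**Lemma A.1.** *Let $u$ be a vector of series with $\partial_{s_0}u=Au$, where $A\in\operatorname{Mat}(\mathcal A)$. Suppose that, for every $t$, the part $u_{\le t}$ with $\operatorname{Re}\alpha_0\le t$ is a finite sum of terms $\zeta_0^\mu s_0^j$ times normally convergent series in the other variables. Then $u$ is convergent.*

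*Proof.* Multiply $u$ by a power of $\zeta_0$, which shifts $A$ by a constant. We may then assume that $\operatorname{Re}\alpha_0\ge1$ for all terms, so that $\|u_{\le t}\|<\infty$ for every $t$.

Integrating $\partial_{s_0}u_\alpha=(Au)_\alpha$ from $s_0$ to $s_0+\infty$ and using (4.2) gives
$$\|u_\alpha\|\le\frac2{\operatorname{Re}\alpha_0}\|(Au)_\alpha\|.$$
Fix the compact set in (4.2), and choose $t_0>4\|A\|$. Multiplication by $A$ does not lower $\operatorname{Re}\alpha_0$. Summing over $t_0<\operatorname{Re}\alpha_0\le t$ therefore gives
$$\|u_{\le t}\|\le\|u_{\le t_0}\|+\tfrac12\|u_{\le t}\|.$$
Hence $\|u\|\le2\|u_{\le t_0}\|$. ∎

**Lemma A.2.** *Assume that there is one edge and that $z$ is fixed.*

1. *A convergent series whose sum vanishes for all large real $s$ is zero.*
2. *If $A\in\operatorname{Mat}(\mathcal A)$, then every solution of $\partial_su=Au$ on $[S,\infty)$ is the sum of a vector of convergent series.*

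*Proof.* (1) Suppose $\|\zeta^Ku\|<\infty$. For large $t$, the terms with $\operatorname{Re}\alpha>t$ sum to $O(e^{-(t-K)s/2})$. So the series is an asymptotic expansion of its sum.

If $u\ne0$, its terms of least real exponent $t$ form a nonzero exponential polynomial. This is not $O(e^{-t's})$ for any $t'>t$, so the sum cannot vanish.

(2) Write $A=A_0+A_+$, with $A_0$ constant and $\operatorname{val}A_+>0$. The operator $\partial_s-\operatorname{ad}A_0$ is surjective on each space $\zeta^\alpha\operatorname{Mat}(\mathbb C[s])$. We can therefore solve
$$\partial_sZ=[A_0,Z]+A_+Z$$
recursively, with $Z=1$ plus terms whose exponents lie in the semigroup generated by those of $A_+$. This semigroup has finitely many elements below any bound on the real part.

By Lemma A.1, $Z$ is convergent. By the estimate in (1), $Z\to1$ as $s\to\infty$. Hence $Ze^{A_0s}$ is a fundamental matrix of solutions, and its entries are convergent series. ∎
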